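\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\sH}{\mathscr H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\rE}{\operatorname{E}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\tr}{\operatorname{tr}}
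\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Asymptotic freeness of Pinsker algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Houdayer and Ioana proved that Haar unitaries lying in distinct factors of a tracial free product have freely independent approximate commutants. For Connes-embeddable factors, Jekel and Kunnawalkam Elayavalli extended this to much larger algebras. We show that in the embeddable setting no free product decomposition is needed. Let $P$ be a diffuse Pinsker algebra of an arbitrary tracial von Neumann algebra $M$. Then $P^{\cU}$, together with everything obtained from it by repeatedly taking commutants of diffuse subalgebras in $M^{\cU}$, is free from $M$ with amalgamation over $P$. The algebras attached in this way to several Pinsker algebras are free if and only if the Pinsker algebras themselves are free. As an application, every maximal amenable subalgebra of a free group factor has Popa's asymptotic orthogonality property, to all orders. We also show that, in amalgamated free products, freeness can fail already for second commutants.
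\end{abstract}

\subjclass[2020]{46L10, 46L54}
\keywords{Free independence; $1$-bounded entropy; Pinsker algebras; Ultraproducts}

\maketitle

\section{Introduction}

Our results compare two subalgebras of an ultrapower: the original algebra, and an enlargement of one of its Pinsker algebras. We first introduce these objects.

\subsection*{Terminology}
Throughout, $(M,\tau)$ is a diffuse tracial von Neumann algebra, not necessarily separable, and $\cU$ is a nonprincipal ultrafilter on $\N$. Subalgebras are unital von Neumann subalgebras. We write $\rE_B$ for the trace-preserving conditional expectation onto a subalgebra $B$, and $X\ominus B=X\cap\ker\rE_B$. Subsets $X_i\subset\ker \rE_B$ are \emph{freely independent} with respect to $\rE_B$ if $\rE_B$ vanishes on every product whose consecutive letters are taken from sets with different indices. Subalgebras $N_i\supset B$ are freely independent with respect to $\rE_B$ if the sets $N_i\ominus B$ are.

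For $Q\subset M$, let $h(Q:M)$ be the $1$-bounded entropy of $Q$ in the presence of $M$ \cite{Ju07,Ha18}. A \emph{Pinsker algebra} is a subalgebra $P\subset M$ that is maximal subject to $h(P:M)\leq0$ \cite{HJNS21}. Each Haar unitary of $M$ lies in exactly one Pinsker algebra. Two subalgebras $P_1,P_2\subset M$ will be called \emph{disjoint} if there is no nonzero partial isometry $w\in M$ with $ww^*\in P_1$, $w^*w\in P_2$ and $w^*P_1w=w^*wP_2w^*w$.

We call a subalgebra $\mathscr N\subset M^{\cU}$ \emph{absorbing} if
\begin{itemize}
\item[(A1)] $\mathscr N$ contains every unitary $w\in M^{\cU}$ such that $w\mathscr Nw^*\cap\mathscr N$ is diffuse, and
\item[(A2)] $\mathscr N$ contains every subalgebra $Q\subset M^{\cU}$ such that $h(Q:M^{\cU})\leq0$ and $Q\cap\mathscr N$ is diffuse.
\end{itemize}
Both conditions pass to intersections. Hence, for a diffuse subalgebra $Q\subset M$, there is a smallest absorbing subalgebra $\widehat Q\subset M^{\cU}$ containing $Q^{\cU}$. By (A1), $\widehat Q$ contains $A'\cap M^{\cU}$ for every diffuse $A\subset\widehat Q$. It therefore contains every Haar unitary that can be joined to one in $Q^{\cU}$ by a chain of consecutively commuting Haar unitaries, that is, the sequential commutation orbits of \cite{KEP25}. By (A2), it contains the Pinsker algebra in $M^{\cU}$ of each of its Haar unitaries.

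\subsection*{Main results}
Let $M=\ast_{i\in I}M_i$ be a tracial free product and let $u_i\in M_i^{\cU}$ be Haar unitaries. Using the free Hilbert transforms of Mei--Ricard \cite{MR17}, Houdayer--Ioana \cite[Theorems A and B]{HI24} proved that the algebras $\{u_i\}'\cap M^{\cU}$ are freely independent. For Connes-embeddable $M_i$, Jekel--Kunnawalkam Elayavalli \cite[Theorem F]{JKE24} went further. They replaced the commutants by sequential commutation orbits, by wq-normalizers, and by algebras of entropy zero meeting $M_i$ diffusely.

Both theorems require $M$ to be a free product and the unitaries to come from its free factors. The first uses this to decompose elements into reduced words, and the second to model the factors by independent Haar random unitaries. We remove these two hypotheses.

\begin{letterthm}\label{thm-A}
Let $P\subset M$ be a diffuse Pinsker algebra. Then $\rE_M(\widehat P)=P$, and $\widehat P$ and $M$ are freely independent in $M^{\cU}$ with respect to $\rE_P$. In other words,
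$$\widehat P\vee M=\widehat P\ast_PM.$$
\end{letterthm}

For a family of Pinsker algebras we obtain necessary and sufficient conditions for freeness, both of which are checked inside $M$.

\begin{letterthm}\label{thm-B}
Let $(P_i)_{i\in I}$ be a family of diffuse Pinsker algebras of $M$.
\begin{itemize}
\item[$(\rm i)$] The algebras $(\widehat P_i\vee M)_{i\in I}$ are freely independent with respect to $\rE_M$ if and only if the $P_i$ are pairwise disjoint.
\item[$(\rm ii)$] The algebras $(\widehat P_i)_{i\in I}$ are freely independent with respect to $\tau^{\cU}$ if and only if the $P_i$ are freely independent with respect to $\tau$.
\end{itemize}
\end{letterthm}

Thus, in any $M$, Haar unitaries have free approximate commutants as soon as their Pinsker algebras are free. Together with the absorption theorem of \cite{HJNS21}, Theorem \ref{thm-B} gives back \cite[Theorem F]{JKE24}, and with it the embeddable case of \cite[Theorem B]{HI24}; see Corollary \ref{cor-free-products}. Both of our theorems are instances of Theorem \ref{thm-general}, which applies to an arbitrary family of diffuse Pinsker algebras.

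Theorem \ref{thm-A} is new even for $P^{\cU}$ in place of $\widehat P$. In that form it says that Pinsker algebras are mixing of all orders, whereas ordinary mixing follows from Hayes' coarseness theorem \cite[Theorem 3.8]{Ha18}. In the language of Ariza Mej\'ia--Chifan--Fern\'andez Quero--Ioana, every diffuse Pinsker algebra is an \emph{asymptotically free factor}. They established this property for $\rL(H)\subset\rL(G)$ when $H$ is hyperbolically embedded in $G$ \cite[Theorem 3.4]{ACFI26}. Their result neither implies nor follows from ours.

Here is the idea of the proof. Let $x_j\in\widehat P$ and $m_j\in M$, and put $z=\rE_M(x_1m_1\cdots m_{k-1}x_k)$. The main point is to show that $z\in P$ when the shorter initial words have zero expectation. By averaging along the ultrafilter, $z$ is close to a polynomial in the $m_j$ whose coefficients have almost no entropy. In a matrix model, this polynomial barely changes when Gaussian noise of \emph{large} variance is added to the $m_j$. The noisy matrices carry almost no information, so $z$ has entropy zero. No concentration of measure on the microstate spaces of $M$ is required, which is why $M$ can be arbitrary.

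\subsection*{Application to free group factors}
By the solution of the Peterson--Thom conjecture \cite{Ha22,BC22,BC23}, the Pinsker algebras of a free group factor are its maximal amenable subalgebras. This leads to statements in which entropy does not appear.

\begin{letterthm}\label{thm-C}
Let $M=\rL(\F_r)$ with $2\leq r\leq\infty$.
\begin{itemize}
\item[$(\rm i)$] Let $P\subset M$ be any maximal amenable subalgebra. Then $\widehat P\vee M=\widehat P\ast_PM$. In particular, for every diffuse $A\subset P^{\cU}$, the sets $(A'\cap M^{\cU})\ominus P$ and $M\ominus P$ are freely independent with respect to $\tau^{\cU}$.
\item[$(\rm ii)$] Let $(u_i)_{i\in I}$ be any Haar unitaries in $M$, and let $P_i$ be the maximal amenable subalgebra containing $u_i$. If the $P_i$ are freely independent, then so are the algebras $\{u_i\}'\cap M^{\cU}$. If the $P_i$ are pairwise disjoint, then the sets $(\{u_i\}'\cap M^{\cU})\ominus M$ are freely independent with respect to $\rE_M$.
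\end{itemize}
\end{letterthm}

For $A=P$ and words of length four, item $(\rm i)$ contains Popa's asymptotic orthogonality property. To our knowledge, that property was available only for particular examples, such as the generator masa \cite{Po83} and the radial masa \cite{CFRW10}. When $P$ is freely complemented, item $(\rm i)$ is essentially contained in \cite{HI24,JKE24}. Free complementation was recently proved for several families of masas \cite{Sh26,GW26}, but we know of no proof for general $P$.

To illustrate item $(\rm ii)$, take any two noncommuting elements $g_1,g_2\in\F_r$. The maximal cyclic subgroups containing them are free from each other and generate maximal amenable subalgebras \cite{BoC15}. So $g_1$ and $g_2$ have free approximate commutants.

\subsection*{Amalgamated free products and the role of embeddability}
The main theorem of \cite{HI24} allows amalgamation, and one may hope that it also extends from commutants to longer chains of commuting unitaries. This is asked in \cite[Problem 27]{KE25}. The answer is negative, even if every unitary in the chain is required to be centered over the amalgam.

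\begin{letterthm}\label{thm-D}
There is a tracial amalgamated free product $M=M_1\ast_BM_2$, with $M_1,M_2$ amenable and $B$ abelian, and there are unitaries $v_0\in M_1$, $v_1,v_2,v_3\in M^{\cU}$ and $v_4\in M_2$, such that
$$[v_0,v_1]=[v_1,v_2]=[v_2,v_3]=[v_3,v_4]=0$$
and $\rE_{B^{\cU}}(v_j^k)=0$ for all $0\leq j\leq4$ and all $k\neq0$.
\end{letterthm}

The unitary $v_2$ is two commutation steps away from both $M_1$ and $M_2$, so second commutants are not free over $B^{\cU}$. Chains of length three are excluded by \cite[Theorem 3.5]{HI24}, and Theorem \ref{thm-D} shows that this length is optimal.

One case remains open. If $M$ is not Connes-embeddable, its only Pinsker algebra is $M$ itself, and Theorems \ref{thm-A} and \ref{thm-B} say nothing. We have neither proved nor disproved Corollary \ref{cor-free-products} for non-embeddable factors. In particular, the non-embeddable and amalgamated cases of \cite{HI24} are not consequences of our results.

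\section{Preliminaries}

\subsection{Microstates and $1$-bounded entropy}
We equip $\bM_N=\bM_N(\C)$ with its normalized trace $\tr$ and the associated norm $\|\cdot\|_2$. On tuples we use the maximum of these norms. For a set $S$ of matrices or tuples, $K_\eps(S)$ is the least number of sets of diameter at most $\eps$ that cover $S$. Likewise, $K^{\rm orb}_\eps(S)$ is the least number of sets of diameter at most $\eps$ whose simultaneous unitary conjugates cover $S$.

Let $F\subset M$ be finite and $\delta>0$. An \emph{$(F,\delta)$-microstate} is a map $\theta:F\to\bM_N$ such that $\|\theta(a)\|_\infty\leq\|a\|_\infty$ for $a\in F$, and
$$\left|\tr\left(\theta(a_1)^{s_1}\cdots\theta(a_l)^{s_l}\right)-\tau\left(a_1^{s_1}\cdots a_l^{s_l}\right)\right|<\delta$$
for all $l\leq1/\delta$, $a_i\in F$ and $s_i\in\{1,*\}$. Denote the set of these maps by $\Gamma_N(F,\delta)$. For a subalgebra $Q\subset M$,
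$$h(Q:M)=\sup_{E,\eps}\ \inf_{F\supset E,\,\delta}\ \limsup_{N\to\infty}\frac1{N^2}\log K^{\rm orb}_\eps\left(\{\theta|_E\mid\theta\in\Gamma_N(F,\delta)\}\right),$$
where $E$ runs over the finite subsets of $Q$. This is the orbital definition of \cite[Appendix A]{Ha18} and \cite{HJKE23}, with all elements used as generators. Passing to real and imaginary parts, or changing the norm cutoffs, does not affect the value. It is immediate that $h(Q:\widetilde M)\leq h(Q:M)$ when $M\subset\widetilde M$.

A statement holds \emph{for fine microstates} if, for some $(F,\delta)$ and all large $N$, it holds on $\Gamma_N(F,\delta)$. Any strict inequality between finitely many $*$-moments of elements of $M$ is inherited by fine microstates. Put
$$D=\operatorname{diag}\left(e^{2\pi{\rm i}b/N}\right)_{b=1}^N\in\bM_N.$$
If $y\in M$ is unitary and $\eta>0$, then for fine microstates $\theta(y)$ is within $\eta$ of a unitary matrix, by polar decomposition. If $y$ is a Haar unitary, the eigenvalues of this matrix are nearly equidistributed. Hence, for fine microstates, $\theta(y)$ is within $\eta$ of a unitary conjugate of $D$.

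The next two results are needed only in Section \ref{sec-applications}.

\begin{thm}[{\cite[Theorem A]{HJNS21}}]\label{thm-HJNS}
Let $M=M_1\ast M_2$, where $M_1$ and $M_2$ are Connes-embeddable. If $Q\subset M$ is a subalgebra such that $Q\cap M_1$ is diffuse and $h(Q:M)\leq0$, then $Q\subset M_1$.
\end{thm}

\begin{thm}[{\cite{Ha22,BC22,BC23}; see \cite[Theorem 2.6]{HJKE23}}]\label{thm-PT}
Let $2\leq r\leq\infty$. A subalgebra of $\rL(\F_r)$ is a Pinsker algebra if and only if it is maximal amenable.
\end{thm}

\subsection{Approximate intertwiners}
Estimates of the following kind are standard in free entropy theory (compare \cite{Ju07,Ha18,JKE24}).

\begin{lem}\label{lem-linear}
For all $\eps,\kappa>0$ there is $\eta\in(0,\eps)$ such that, for all large $N$ and every unitary $Y\in\bM_N$,
$$K_\eps\left(\{W\in\bM_N\mid\|W\|_2\leq1,\ \|YW-WD\|_2\leq\eta\}\right)\leq e^{\kappa N^2}.$$
\end{lem}

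\begin{proof}
Pick $\rho\in(0,1)$ with $2\rho\log(1+8/\eps)\leq\kappa$, and set $\eta=\rho\eps/4$. The operator $W\mapsto YWD^*$ is unitary on $(\bM_N,\|\cdot\|_2)$. Its eigenvalues are $\lambda_ae^{-2\pi{\rm i}b/N}$, where $\lambda_1,\dots,\lambda_N$ are those of $Y$. For $N\geq2/\rho$ and each $a$, at most $\rho N/2+1\leq\rho N$ values of $b$ give an eigenvalue within $\rho$ of $1$. The corresponding spectral subspace thus has real dimension at most $2\rho N^2$.

Every $W$ under consideration is within $\eta/\rho=\eps/4$ of the unit ball of this subspace. That ball is covered by at most $(1+8/\eps)^{2\rho N^2}$ balls of radius $\eps/4$.
\end{proof}

\subsection{Ultrapowers}
If $x=(x_n)^{\cU}\in M^{\cU}$, then $\rE_M(x)$ is the weak limit of $x_n$ along $\cU$. Every $x$ has a lift with $\|x_n\|_\infty\leq\|x\|_\infty$, and unitaries lift to unitaries.

Let $\sH(M)$ be the set of Haar unitaries of $M$. Every $v\in\sH(M^{\cU})$ lifts to a sequence in $\sH(M)$. Indeed, take a unitary lift $(v_n')$. Inside a masa containing $v_n'$, which is diffuse, write $v_n'=\exp(2\pi{\rm i}q_n(s_n))$, where $s_n$ is uniformly distributed on $[0,1]$ and $q_n$ is the quantile function of $\arg(v'_n)/2\pi$. Since $v$ is Haar, $q_n$ tends to the identity in measure along $\cU$. So $(\exp(2\pi{\rm i}s_n))_n$ is the required lift.

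\section{A two-sided entropy}

Entropy can be computed from microstates in which one diffuse element is held fixed \cite{Ju07,Ha18}. In order to treat several Pinsker algebras at once, we use a variant in which the left and right bases may diagonalize different unitaries.

\subsection{Framed microstates}

\begin{df}
A \emph{framed $(F,\delta)$-microstate} consists of $\theta\in\Gamma_N(F,\delta)$ and, for each $u\in F\cap\sH(M)$, a unitary $V_u\in\bM_N$ with $\|V_u^*\theta(u)V_u-D\|_2<\delta$. For $x\in F$ and $u,v\in F\cap\sH(M)$, write
$$[x]_{u,v}=V_u^*\,\theta(x)\,V_v.$$
Let $S_N(u,x,v;F,\delta)$ be the set of all matrices obtained in this way, and define
$$h_\eps(u,x,v)=\inf_{F\ni u,x,v,\ \delta>0}\ \limsup_{N\to\infty}\frac1{N^2}\log^+K_\eps\left(S_N(u,x,v;F,\delta)\right).$$
\end{df}

These sets shrink as $F$ grows and $\delta$ decreases. When estimating $h_\eps$, we may therefore assume that the framed microstates are as fine as we wish.

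\begin{lem}\label{lem-calculus}
Let $u,v,w\in\sH(M)$, $x,y\in M$, $\lambda\in\C$ and $\eps>0$. Then:
\begin{itemize}
\item[$(\rm i)$] $h_\eps(u,1,u)=h_\eps(u,u,u)=0$.
\item[$(\rm ii)$] If $\|x-y\|_2<\eps$, then $h_{3\eps}(u,y,v)\leq h_\eps(u,x,v)$.
\item[$(\rm iii)$] $h_{(|\lambda|+2)\eps}(u,\lambda x+y,v)\leq h_\eps(u,x,v)+h_\eps(u,y,v)$.
\item[$(\rm iv)$] $h_{2\eps}(v,x^*,u)\leq h_\eps(u,x,v)$.
\item[$(\rm v)$] $h_{(\|x\|_\infty+\|y\|_\infty+1)\eps}(u,xy,w)\leq h_\eps(u,x,v)+h_\eps(v,y,w)$.
\end{itemize}
\end{lem}

\begin{proof}
For fine framed microstates, the matrices
$$[1]_{u,u},\quad[u]_{u,u},\quad[\lambda x+y]_{u,v},\quad[x^*]_{v,u},\quad[xy]_{u,w}$$
are within $\eps/2$ of
$$1,\quad D,\quad\lambda[x]_{u,v}+[y]_{u,v},\quad[x]_{u,v}^*,\quad[x]_{u,v}[y]_{v,w},$$
respectively. In case $(\rm ii)$ we also have $\|[x]_{u,v}-[y]_{u,v}\|_2<\eps$. Each inequality follows by grouping the framed microstates according to the covering sets that contain the matrices associated with its right-hand side.
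\end{proof}

For sequences $\bu=(u_n)$ and $\bv=(v_n)$ in $\sH(M)$, put
$$\cP(\bu,\bv)=\left\{(x_n)^{\cU}\in M^{\cU}\ \middle|\ \lim_{n\to\cU}h_\eps(u_n,x_n,v_n)=0\text{ for every }\eps>0\right\}.$$
By Lemma \ref{lem-calculus}, membership does not depend on the lift $(x_n)$, the set $\cP(\bu,\bv)$ is a $\|\cdot\|_2$-closed linear subspace of $M^{\cU}$, and
\begin{equation}\label{eq-category}
1\in\cP(\bu,\bu),\qquad\cP(\bu,\bv)^*=\cP(\bv,\bu),\qquad\cP(\bu,\bv)\,\cP(\bv,\bw)\subset\cP(\bu,\bw).
\end{equation}
In particular, $\cP(\bu,\bu)$ is a von Neumann algebra. We identify elements of $\sH(M)$ with constant sequences and set
$$P(u,v)=\cP(u,v)\cap M=\{x\in M\mid h_\eps(u,x,v)=0\text{ for every }\eps>0\}.$$
The spaces $P(u,v)$ satisfy \eqref{eq-category} as well. Moreover, $u\in P(u,u)$ and $P(u,u)^{\cU}\subset\cP(u,u)$.

\subsection{Comparison with Pinsker algebras}

\begin{prop}\label{prop-Pinsker}
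Let $Q\subset M$ be a subalgebra containing a Haar unitary $u$. Then $h(Q:M)\leq0$ if and only if $Q\subset P(u,u)$. Consequently, $P(u,u)$ is the Pinsker algebra containing $u$.
\end{prop}

\begin{proof}
Suppose that $Q\subset P(u,u)$. Fix a finite set $E\subset Q$ and $\eps,\kappa>0$. Choose $(F,\delta)$ such that $K_\eps(S_N(u,x,u;F,\delta))\leq e^{\kappa N^2}$ for all $x\in E$ and all large $N$. Every sufficiently fine microstate $\theta$ can be completed to a framed $(F,\delta)$-microstate, and then $\theta|_E$ is unitarily conjugate to $([x]_{u,u})_{x\in E}$. So the orbital covering number is at most $e^{|E|\kappa N^2}$. Hence $h(Q:M)\leq0$.

Conversely, suppose that $h(Q:M)\leq0$, and let $x\in Q$ be a contraction. Fix $\eps,\kappa>0$ and let $\eta$ be given by Lemma \ref{lem-linear}. Choose $F\ni u,x$ and $\delta<\eta/3$ such that, for large $N$, the pairs $(\theta(u),\theta(x))$ have orbital covering number at most $e^{\kappa N^2}$ at scale $\eta/3$. This divides the framed $(F,\delta)$-microstates into at most $e^{\kappa N^2}$ classes.

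Fix one member of a class, and mark its matrices with a superscript $0$. For every member of that class there is a unitary $W$ with
$$\|[a]_{u,u}-W[a]^0_{u,u}W^*\|_2\leq\eta/3\qquad\text{for }a\in\{u,x\}.$$
Taking $a=u$ gives $\|DW-WD\|_2\leq\eta$. By Lemma \ref{lem-linear}, these $W$ are covered by at most $e^{\kappa N^2}$ sets of diameter at most $\eps$. Taking $a=x$, we conclude that $h_{3\eps}(u,x,u)\leq2\kappa$. Thus $x\in P(u,u)$.
\end{proof}

\begin{lem}\label{lem-conjugation}
Let $u\in\sH(M)$, let $\bv$ be a sequence in $\sH(M)$, and put $v=(v_n)^{\cU}$. If $w\in M^{\cU}$ is a unitary with $wvw^*\in\cP(u,u)$, then $w\in\cP(u,\bv)$.
\end{lem}

\begin{proof}
Lift $w$ to unitaries $w_n$, and put $y_n=w_nv_nw_n^*$. Fix $\eps,\kappa>0$ and let $\eta$ be given by Lemma \ref{lem-linear}. It is enough to show that, for every $n$,
$$h_\eps(u,w_n,v_n)\leq h_{\eta/4}(u,y_n,u)+\kappa.$$
For fine framed microstates, $[y_n]_{u,u}$ is within $\eta/4$ of a unitary. Since $y_nw_n=w_nv_n$, we also have
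$$\|[y_n]_{u,u}[w_n]_{u,v_n}-[w_n]_{u,v_n}D\|_2\leq\eta/2.$$
Consider the framed microstates for which $[y_n]_{u,u}$ lies in a given set of diameter at most $\eta/4$. A single unitary $Y$ is within $\eta/2$ of all these matrices, and then $\|Y[w_n]_{u,v_n}-[w_n]_{u,v_n}D\|_2\leq\eta$. Lemma \ref{lem-linear} gives the inequality.
\end{proof}

\begin{prop}\label{prop-absorbing}
Let $u\in\sH(M)$ and $P=P(u,u)$. Then $\cP(u,u)$ is absorbing. In particular, $\widehat P\subset\cP(u,u)$.
\end{prop}

\begin{proof}
Let $v\in\cP(u,u)$ be a Haar unitary, and let $\bv$ be a lift of $v$ in $\sH(M)$. Lemma \ref{lem-conjugation} with $w=1$ gives $1\in\cP(u,\bv)$. By \eqref{eq-category},
\begin{equation}\label{eq-base-point}
\cP(u,\bv)\subset\cP(u,u)\qquad\text{and}\qquad\cP(\bv,\bv)\subset\cP(u,u).
\end{equation}

(A1) If $w\cP(u,u)w^*\cap\cP(u,u)$ is diffuse, we can choose $v$ so that $wvw^*\in\cP(u,u)$. Lemma \ref{lem-conjugation} and \eqref{eq-base-point} show that $w\in\cP(u,u)$.

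(A2) Suppose that $h(Q:M^{\cU})\leq0$ and that $Q\cap\cP(u,u)$ is diffuse. Choose $v$ in this intersection. For each $a\in M^{\cU}$, fix a lift $(a_n)$ with $\|a_n\|_\infty\leq\|a\|_\infty$. Use Haar lifts for Haar unitaries, and use $\bv$ for $v$.

Let $x\in Q$ and $\eps,\kappa>0$. By Proposition \ref{prop-Pinsker} applied to $M^{\cU}$, there are a finite set $F\subset M^{\cU}$ and $\delta>0$ such that $K_\eps(S_N(v,x,v;F,\delta))\leq e^{\kappa N^2}$ for large $N$. Put $F_n=\{a_n\mid a\in F\}$. For $\cU$-almost every $n$, the $*$-moments of $(a_n)_{a\in F}$ of degree at most $1/\delta$ are within $\delta/2$ of those of $F$. For such $n$, composition with $a\mapsto a_n$ turns framed $(F_n,\delta/2)$-microstates into framed $(F,\delta)$-microstates. Hence $h_\eps(v_n,x_n,v_n)\leq\kappa$. Therefore $x\in\cP(\bv,\bv)\subset\cP(u,u)$.
\end{proof}

The off-diagonal spaces consist of intertwiners. The following lemma is closely related to the dichotomy for pairs of Pinsker algebras in \cite{HJKE23}.

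\begin{lem}\label{lem-off-diagonal}
Let $(u_i)_{i\in I}$ be a family in $\sH(M)$, put $P_i=P(u_i,u_i)$, and let $i\neq j$.
\begin{itemize}
\item[$(\rm i)$] If $P_i$ and $P_j$ are disjoint, then $P(u_i,u_j)=\{0\}$.
\item[$(\rm ii)$] If the family $(P_l)_{l\in I}$ is freely independent, then $P(u_i,u_j)$ is orthogonal to $Q=\bigvee_lP_l$.
\end{itemize}
\end{lem}

\begin{proof}
Let $x\in P(u_i,u_j)$ have polar decomposition $x=w_0|x|$. Then $|x|\in P_j$. For $s>0$, the partial isometry $w_0\mathbf 1_{[s,\infty)}(|x|)$ belongs to $xP_j\subset P(u_i,u_j)$, and $x$ is the integral of these partial isometries over $s$. So $P(u_i,u_j)$ lies in the closed linear span of its partial isometries. By \eqref{eq-category}, each such partial isometry $w$ satisfies $w^*P_iw\subset P_j$ and $wP_jw^*\subset P_i$. Hence $ww^*\in P_i$, $w^*w\in P_j$ and $w^*P_iw=w^*wP_jw^*w$. This proves $(\rm i)$.

For $(\rm ii)$, take a nonzero $w$ as above and put $p=ww^*$. Choose unitaries $a_n\in pP_ip$ tending weakly to $0$, and put $b_n=w^*a_n^*w\in P_j$. Then $a_nwb_n=w$. As a $P_i$-$P_j$-bimodule, $\rL^2(Q)$ is a multiple of $\rL^2(P_i)\otimes\rL^2(P_j)$. So, for $y\in Q$, the sequence $a_n^*yb_n^*$ tends weakly to $0$ in $\rL^2(Q)$. Thus
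$$\langle y,w\rangle=\langle a_n^*yb_n^*,\rE_Q(w)\rangle\longrightarrow0.\qedhere$$
\end{proof}

\section{Proofs of Theorems \ref{thm-A} and \ref{thm-B}}

\subsection{A packing estimate}
Fix integers $k,L\geq1$. Given an array $X=(X_{j,i})_{1\leq j\leq k,\,1\leq i\leq L}$ and a tuple $B=(B_1,\dots,B_{k-1})$ of matrices in $\bM_N$, define
\begin{gather*}
W_{j,i}(X,B)=X_{1,i}B_1X_{2,i}\cdots B_{j-1}X_{j,i},\qquad\Phi(X,B)=\frac1L\sum_{i=1}^LW_{k,i}(X,B),\\
\Delta_j(X,B)=\frac1{L^2}\sum_{i,i'=1}^L\left|\tr\left(W_{j,i}(X,B)^*W_{j,i'}(X,B)\right)\right|.
\end{gather*}
The next lemma says that $\Phi(X,\cdot)$ takes few values on the tuples $B$ whose proper initial words are nearly orthogonal. The Gaussian shift in its proof is a classical device, familiar from the dual Sudakov inequality \cite[Section 3.3]{LT91}. We apply it to a nonlinear map.

\begin{lem}\label{lem-packing}
Let $\eps,t>0$ and let $X$ be an array of contractions. Let $\mathcal B$ be the set of tuples $B$ of contractions such that
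$$\Delta_j(X,B)\leq\frac{\eps^2}{2(1+t^2)^{k-1}}\qquad\text{for all }1\leq j<k.$$
Then $K_{4\eps}(\{\Phi(X,B)\mid B\in\mathcal B\})\leq4\exp\left(2(k-1)N^2/t^2\right)$.
\end{lem}

\begin{proof}
We may assume that $k\geq2$. Let $G_1,\dots,G_{k-1}$ be independent random matrices in $\bM_N$ whose entries are independent centered complex Gaussians with $\mathbb E|(G_j)_{ab}|^2=1/N$. For every $A\in\bM_N$,
\begin{equation}\label{eq-Ginibre}
\mathbb E\,[G_j^*AG_j]=\tr(A)1.
\end{equation}

Fix $B\in\mathcal B$. By multilinearity,
$$\Phi(X,B+tG)-\Phi(X,B)=\sum_{\emptyset\neq J\subset\{1,\dots,k-1\}}t^{|J|}\Phi_J,$$
where $\Phi_J$ is obtained from $\Phi(X,B)$ by substituting $G_j$ for $B_j$ when $j\in J$. Since the $G_j$ are independent and centered, the random matrices $\Phi_J$ are pairwise orthogonal for the inner product $\mathbb E\tr(Y^*Z)$. If $J=\{j_1<\dots<j_r\}$, then
$$\Phi_J=\frac1L\sum_{i=1}^LY_{0,i}G_{j_1}Y_{1,i}\cdots G_{j_r}Y_{r,i},$$
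where the $Y_{s,i}$ are deterministic contractions and $Y_{0,i}=W_{j_1,i}(X,B)$. Applying \eqref{eq-Ginibre} to $G_{j_1},\dots,G_{j_r}$ in turn, we find
$$\mathbb E\|\Phi_J\|_2^2=\frac1{L^2}\sum_{i,i'=1}^L\ \prod_{s=0}^r\tr(Y_{s,i}^*Y_{s,i'})\leq\Delta_{j_1}(X,B).$$
Since $\sum_Jt^{2|J|}\leq(1+t^2)^{k-1}$, it follows that
\begin{equation}\label{eq-noise}
\mathbb E\|\Phi(X,B+tG)-\Phi(X,B)\|_2^2\leq\eps^2/2.
\end{equation}

Let $\mu_B$ be the law of $B+tG$ on $\bM_N^{k-1}$, let $\mu_0$ be the law of $tG$, and put
$$\Omega_B=\{Y\in\bM_N^{k-1}\mid\|\Phi(X,Y)-\Phi(X,B)\|_2\leq\eps\}.$$
By \eqref{eq-noise} and Markov's inequality, $\mu_B(\Omega_B)\geq1/2$. Completing the square in each matrix entry gives
$$\int\left(\frac{d\mu_B}{d\mu_0}\right)^2d\mu_0=\exp\Big(\frac{2N^2}{t^2}\sum_{j=1}^{k-1}\|B_j\|_2^2\Big)\leq\exp\left(2(k-1)N^2/t^2\right).$$
The Cauchy--Schwarz inequality now yields
$$\mu_0(\Omega_B)\geq\tfrac14\exp\left(-2(k-1)N^2/t^2\right).$$

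The sets $\Omega_B$ and $\Omega_{B'}$ are disjoint whenever $\|\Phi(X,B)-\Phi(X,B')\|_2>2\eps$. Hence any set of values of $\Phi(X,\cdot)$ on $\mathcal B$ with mutual distances greater than $2\eps$ has at most $4\exp(2(k-1)N^2/t^2)$ elements. The closed balls of radius $2\eps$ around a maximal such set form the required cover.
\end{proof}

\subsection{Conditional expectations of words}
The following proposition is the heart of the paper. Note that no assumption is made on the elements $m_j$.

\begin{prop}\label{prop-key}
Let $k\geq1$. For $1\leq j\leq k$, let $u_j,v_j\in\sH(M)$ and $x_j\in\cP(u_j,v_j)$. Let $m_1,\dots,m_{k-1}\in M$, and put $w_j=x_1m_1x_2\cdots m_{j-1}x_j$. If $\rE_M(w_j)=0$ for all $1\leq j<k$, then
$$\rE_M(w_k)\in P(u_1,v_k).$$
In particular, $\rE_M(\cP(u,v))=P(u,v)$ for all $u,v\in\sH(M)$.
\end{prop}

\begin{proof}
We may assume that the $m_j$ are contractions and that $x_j=(x_{j,n})^{\cU}$ with contractions $x_{j,n}$. Put
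$$w_{j,n}=x_{1,n}m_1\cdots m_{j-1}x_{j,n},\qquad z_j=\rE_M(w_j),\qquad z=z_k.$$
Fix $\eps,\kappa>0$. Choose $t>0$, then an integer $L$, and then $\eta$, so that
\begin{equation}\label{eq-constants}
\frac{2k}{t^2}\leq\kappa,\qquad\frac{16(1+t^2)^k}{L}\leq\eps^2,\qquad\eta=\frac1{kL}.
\end{equation}

\medskip\noindent\textbf{Step 1: averaging along the ultrafilter.}
Along $\cU$, the sequence $w_{j,n}-z_j$ tends weakly to $0$ and $h_\eta(u_j,x_{j,n},v_j)$ tends to $0$. We can therefore choose indices $n_1,\dots,n_L$, one after the other, such that for all $j$ and all $i\neq i'$,
\begin{equation}\label{eq-choice}
h_\eta(u_j,x_{j,n_i},v_j)<\frac{\kappa}{kL}\qquad\text{and}\qquad\left|\langle w_{j,n_i}-z_j,\,w_{j,n_{i'}}-z_j\rangle\right|<\frac1L.
\end{equation}
Recall that $\|z\|_\infty\leq1$ and that $z_j=0$ for $j<k$. Separating the terms with $i=i'$, we obtain
\begin{equation}\label{eq-average}
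\Big\|\frac1L\sum_{i=1}^Lw_{k,n_i}-z\Big\|_2^2<\frac5L,\qquad\frac1{L^2}\sum_{i,i'=1}^L|\tau(w_{j,n_i}^*w_{j,n_{i'}})|<\frac2L\quad(j<k).
\end{equation}

\medskip\noindent\textbf{Step 2: passing to matrices.}
To a framed microstate of $M$, associate the contractions
$$X_{j,i}=[x_{j,n_i}]_{u_j,v_j},\qquad B_j=[m_j]_{v_j,u_{j+1}},\qquad Z=[z]_{u_1,v_k}.$$
The inner frames cancel, so that
$$W_{j,i}(X,B)=V_{u_1}^*\,\theta(x_{1,n_i})\theta(m_1)\cdots\theta(m_{j-1})\theta(x_{j,n_i})\,V_{v_j}.$$
By \eqref{eq-average}, fine framed microstates satisfy
\begin{equation}\label{eq-matrix}
\|\Phi(X,B)-Z\|_2^2<\frac5L\qquad\text{and}\qquad\Delta_j(X,B)<\frac2L\quad(j<k).
\end{equation}
By \eqref{eq-choice}, we can fix $(F,\delta)$ so that, for large $N$, \eqref{eq-matrix} holds and each of the $kL$ matrices $X_{j,i}$ ranges over at most $e^{\kappa N^2/(kL)}$ sets of diameter at most $\eta$. The framed $(F,\delta)$-microstates then fall into at most $e^{\kappa N^2}$ classes, in each of which the arrays $X$ are within $\eta$ of one another.

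\medskip\noindent\textbf{Step 3: counting inside one class.}
Fix a class, and let $X^0$ be the array of one of its members. For every member of the class,
$$\|W_{j,i}(X,B)-W_{j,i}(X^0,B)\|_2\leq k\eta=\frac1L.$$
Combining this with \eqref{eq-matrix} and \eqref{eq-constants}, we get
$$\|\Phi(X^0,B)-Z\|_2\leq\frac4{\sqrt L}\leq\eps,\qquad\Delta_j(X^0,B)\leq\frac4L\leq\frac{\eps^2}{2(1+t^2)^{k-1}}\quad(j<k).$$
Lemma \ref{lem-packing}, applied to $X^0$, shows that the matrices $Z$ arising from this class are covered by at most $4e^{\kappa N^2}$ sets of diameter at most $6\eps$.

Summing over the classes gives $h_{6\eps}(u_1,z,v_k)\leq2\kappa$. Since $\eps$ and $\kappa$ were arbitrary, $z\in P(u_1,v_k)$. The last assertion is the case $k=1$.
\end{proof}

\begin{thm}\label{thm-general}
Let $k\geq1$. For $1\leq j\leq k$, let $u_j,v_j\in\sH(M)$ and $x_j\in\cP(u_j,v_j)\ominus M$. For $1\leq j<k$, let $m_j\in M$ be orthogonal to $P(v_j,u_{j+1})$. Then
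$$\rE_M(x_1m_1x_2\cdots m_{k-1}x_k)=0.$$
\end{thm}

\begin{proof}
We use induction on $k$, the case $k=1$ being the hypothesis on $x_1$. Let $k\geq2$ and put $z=\rE_M(x_1m_1\cdots m_{k-1}x_k)$. The induction hypothesis allows us to apply Proposition \ref{prop-key}, so $z\in P(u_1,v_k)$. By \eqref{eq-category},
$$y=x_kz^*x_1\in\cP(u_k,v_1).$$
Write $y=y_0+y_1$ with $y_0=\rE_M(y)$. Proposition \ref{prop-key} gives $y_0\in P(u_k,v_1)$, and hence $y_1\in\cP(u_k,v_1)\ominus M$. By traciality,
$$\|z\|_2^2=\tau^{\cU}(x_1m_1\cdots m_{k-1}x_kz^*)=\tau^{\cU}(m_1x_2\cdots x_{k-1}m_{k-1}y).$$

If $k=2$, the right-hand side is $\tau(m_1y_0)$. This vanishes because $y_0^*\in P(v_1,u_2)$. If $k\geq3$, the right-hand side is
$$\tau\big(m_1\rE_M(x_2m_2\cdots x_{k-1})\,m_{k-1}y_0\big)+\tau\big(m_1\rE_M(x_2m_2\cdots x_{k-1}m_{k-1}y_1)\big).$$
Both conditional expectations vanish by the induction hypothesis, applied with $k-2$ and $k-1$ respectively. Thus $z=0$.
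\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Choose a Haar unitary $u\in P$. By Propositions \ref{prop-Pinsker} and \ref{prop-absorbing}, $P=P(u,u)$ and $\widehat P\subset\cP(u,u)$. Proposition \ref{prop-key} gives $\rE_M(\widehat P)=P$, so that
$$\widehat P\ominus P\subset\cP(u,u)\ominus M.$$
Consider an alternating word in $\widehat P\ominus P$ and $M\ominus P$ that has at least one letter from $\widehat P\ominus P$. It has the form
\begin{equation}\label{eq-word}
m_0\,x_1m_1\cdots m_{k-1}x_k\,m_k,
\end{equation}
with $k\geq1$, $x_j\in\widehat P\ominus P$, $m_1,\dots,m_{k-1}\in M\ominus P$ and $m_0,m_k\in M$. By Theorem \ref{thm-general}, $\rE_M$ vanishes on it. Since $\rE_P=\rE_P\circ\rE_M$, so does $\rE_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Choose Haar unitaries $u_i\in P_i$, so that $P_i=P(u_i,u_i)$ and $\widehat P_i\subset\cP(u_i,u_i)$.

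$(\rm i)$ Assume that the $P_i$ are pairwise disjoint. The $*$-algebra generated by $M$ and $\widehat P_i$ is spanned by $M$ and the words \eqref{eq-word} for $P=P_i$. By Kaplansky's density theorem, it suffices to check that $\rE_M$ vanishes on products of such words in which consecutive words have different indices. At a junction between indices $i\neq j$, the intervening element of $M$ is automatically orthogonal to $P(u_i,u_j)$, which is $\{0\}$ by Lemma \ref{lem-off-diagonal}$(\rm i)$. Hence Theorem \ref{thm-general} applies.

Conversely, suppose that a partial isometry $w$ witnesses that $P_i$ and $P_j$ are not disjoint, where $i\neq j$. Put $p=ww^*$. Choose a unitary $x\in(pP_ip)^{\cU}$ with $\rE_M(x)=0$. Then $w^*xw\in P_j^{\cU}$, so $x$ lies in both $\widehat P_i\vee M$ and $\widehat P_j\vee M$. As $\rE_M(xx^*)=p\neq0$, these algebras are not freely independent with respect to $\rE_M$.

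$(\rm ii)$ Necessity is clear, since $P_i\subset\widehat P_i$. Assume that the $P_i$ are freely independent. Let $a_l\in\widehat P_{i_l}\ominus\C1$ for $1\leq l\leq d$, with $i_1\neq i_2\neq\dots\neq i_d$. By Theorem \ref{thm-A}, we can write $a_l=p_l+y_l$ with $p_l\in P_{i_l}\ominus\C1$ and $y_l\in\widehat P_{i_l}\ominus M$. Expand the product $a_1\cdots a_d$. The term $p_1\cdots p_d$ has trace zero. Every other term has the form
$$m_0\,y_{l_1}m_1\cdots m_{k-1}y_{l_k}\,m_k,$$
where each $m_s$ is a possibly empty product of consecutive letters $p_l$.

Fix $1\leq s<k$, and put $i=i_{l_s}$ and $j=i_{l_{s+1}}$. If $i\neq j$, then $m_s$ is orthogonal to $P(u_i,u_j)$ by Lemma \ref{lem-off-diagonal}$(\rm ii)$. If $i=j$, then $m_s$ is a nonempty reduced word whose first and last letters have indices different from $i$. By freeness, $m_s$ is orthogonal to $P_i=P(u_i,u_j)$. Theorem \ref{thm-general} shows that the term has trace zero. Therefore $\tau^{\cU}(a_1\cdots a_d)=0$.
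\end{proof}

\section{Proofs of Theorems \ref{thm-C} and \ref{thm-D}}\label{sec-applications}

\subsection{Free group factors and free products}

\begin{proof}[Proof of Theorem \ref{thm-C}]
Maximal amenable subalgebras of $M$ are diffuse, and they are Pinsker algebras by Theorem \ref{thm-PT}. By (A1), $A'\cap M^{\cU}\subset\widehat P$ for every diffuse $A\subset P^{\cU}$, and $\{u_i\}'\cap M^{\cU}\subset\widehat P_i$. So $(\rm i)$ follows from Theorem \ref{thm-A}, and $(\rm ii)$ follows from Theorem \ref{thm-B}.
\end{proof}

We next derive the known statement for free products, in a form that contains the three parts of \cite[Theorem F]{JKE24}. That theorem allows ultrafilters on any set, and so do our proofs of freeness, in which the index set plays no role.

\begin{cor}\label{cor-free-products}
Let $M=\ast_{i\in I}M_i$ be a free product of diffuse Connes-embeddable tracial von Neumann algebras. Then the algebras $(\widehat{M_i})_{i\in I}$ are freely independent in $M^{\cU}$ with respect to $\tau^{\cU}$.
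\end{cor}

\begin{proof}
Put $Q_i=M_i\mathbin{\overline\otimes}\rL^\infty[0,1]$ and $Q=\ast_{i\in I}Q_i\supset M$. Let $u_i$ be a central Haar unitary of $Q_i$. By Proposition \ref{prop-absorbing} and (A1), the Pinsker algebra of $u_i$ in $Q$ contains $Q_i$. Free products of Connes-embeddable algebras are Connes-embeddable \cite{Vo98}, so this Pinsker algebra equals $Q_i$ by Theorem \ref{thm-HJNS}.

By Theorem \ref{thm-B}$(\rm ii)$, the algebras $\widehat{Q_i}\subset Q^{\cU}$ are freely independent. Since $h(\,\cdot:Q^{\cU})\leq h(\,\cdot:M^{\cU})$, the algebra $\widehat{Q_i}\cap M^{\cU}$ is absorbing in $M^{\cU}$. It contains $M_i^{\cU}$, and therefore it contains $\widehat{M_i}$.
\end{proof}

\subsection{A chain of length four}

\begin{proof}[Proof of Theorem \ref{thm-D}]
Take two copies of $\Z\wr\Z$,
$$\Lambda=\Big(\bigoplus_{n\in\Z}\langle e_n\rangle\Big)\rtimes\langle s\rangle,\qquad\Lambda'=\Big(\bigoplus_{n\in\Z}\langle f_n\rangle\Big)\rtimes\langle s'\rangle,$$
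where $se_ns^{-1}=e_{n+1}$ and $s'f_ns'^{-1}=f_{n+1}$. Put $\Sigma=\langle e_n\mid n\geq1\rangle$ and $\Sigma'=\langle f_n\mid n\leq-1\rangle$, and define
$$G_1=\Lambda\times\Sigma',\qquad G_2=\Sigma\times\Lambda',\qquad H=\Sigma\times\Sigma',\qquad G=G_1\ast_HG_2.$$
Let $M_i=\rL(G_i)$, $B=\rL(H)$ and $M=\rL(G)$. The groups $G_i$ are amenable and $H$ is abelian. We identify group elements with the corresponding unitaries.

Put $g=s's\in G$. Since $s'$ commutes with $\Sigma$ and $s$ commutes with $\Sigma'$,
$$ge_ng^{-1}=e_{n+1}\quad(n\geq0),\qquad g^{-1}f_ng=f_{n-1}\quad(n\leq0).$$
For $n\in\Z$, set $a_n=g^ne_0g^{-n}$ and $b_n=g^nf_0g^{-n}$. Then $a_n=e_n$ for $n\geq0$. Conjugating by a large power of $g$, we see that all the $a_n$ commute with each other. In the same way, all the $b_n$ commute with each other.

The inclusions $G_i\subset\Lambda\times\Lambda'$ induce a homomorphism $\pi:G\to\Lambda\times\Lambda'$, and we have
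$$\pi(g)=(s,s'),\qquad\pi(a_n)=e_n,\qquad\pi(b_n)=f_n.$$
Consequently, $\langle a_n\mid n\leq0\rangle$ and $\langle b_n\mid n\geq0\rangle$ are free abelian on the indicated generators, and both intersect $H$ trivially. Moreover, $g^k\notin H$ for $k\neq0$. So the unitaries $v_0=a_0\in M_1$, $v_2=g$ and $v_4=b_0\in M_2$ satisfy $\rE_B(v_j^k)=0$ for $k\neq0$.

Let $\Psi$ be the standard normal distribution function and put $\varphi=\exp(2\pi{\rm i}\Psi)$, a Lipschitz function on $\mathbb R$. Define
$$y_n=\frac1{\sqrt{2n}}\sum_{l=1}^n(a_{-l}+a_{-l}^*),\qquad v_1=(\varphi(y_n))^{\cU}.$$
Then $v_1$ commutes with $v_0$. The elements $y_n$ and $gy_ng^{-1}$ commute, and $\|gy_ng^{-1}-y_n\|_2\leq4/\sqrt{2n}$. Hence $v_1$ also commutes with $v_2$. Finally, for $k\neq0$,
$$\rE_B(\varphi(y_n)^k)=\tau(\varphi(y_n)^k)1\longrightarrow0$$
by the classical central limit theorem. Thus $\rE_{B^{\cU}}(v_1^k)=0$.

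Replacing $a_{-l}$ by $b_l$ in the definition of $v_1$ gives a unitary $v_3$ that commutes with $v_2$ and $v_4$ and satisfies $\rE_{B^{\cU}}(v_3^k)=0$ for $k\neq0$.
\end{proof}

\end{document}
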